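\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\ran}{r_{\mathrm{an}}}
\DeclareMathOperator{\Sel}{Sel}
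\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ord}{ord}

\title{Goldfeld's conjecture for small twists and elliptic curves ordered by height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goldfeld's conjecture for the sextic twists $y^2=x^3-432d$, ordered by $|d|$, predicts that ranks 0 and 1 each have density $1/2$. Kriz and Li showed that both have positive density. We obtain the predicted densities, up to an arbitrarily small error, on explicit sets of positive density: among the $d$ divisible by a large cube, the $2^\infty$-Selmer coranks 0 and 1 each have lower density at least $1/2-\varepsilon$. The same holds in the family of all elliptic curves ordered by height. Recent 2-converse theorems turn these coranks into analytic ranks. The main new tool is a theorem on 2-adic lifts of random matrices over $\F_2$, which deduces the distribution of $2^\infty$-Selmer coranks from first moments modulo 2.
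\end{abstract}

\maketitle

\section{Introduction}

\subsection{Goldfeld's conjecture}
For an elliptic curve $E/\Q$, write $\ran(E)$ for its analytic rank, $s_2(E)$ for the corank of its $2^\infty$-Selmer group, and $E^{(D)}$ for its twist by $\Q(\sqrt D)$. Goldfeld \cite{Gol} conjectured that half of the $E^{(D)}$ have analytic rank 0 and half have analytic rank 1. Kriz and Li \cite{KL} obtained positive proportions when $E$ has a rational 3-isogeny.

Since then, Smith \cite{Smi25} has shown for every $E$ that $s_2(E^{(D)})$ takes each of the values 0 and 1 with density $1/2$. Goldfeld's conjecture then follows from the \emph{2-converse}
\begin{equation}\label{eq:converse}
s_2(E)=r\in\{0,1\}\quad\Longrightarrow\quad \ran(E)=r .
\end{equation}
For $r=0$ and CM curves over $\Q$, \eqref{eq:converse} is a theorem of Burungale--Tian \cite{BT1}. A proof for all $E/\Q$ and both values of $r$ has been announced in the preprint \cite{OAI}, and the preprint \cite{BT2} gives another proof for $r=0$.

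The second main theorem of \cite{KL} concerns the sextic twists
$$E_d: y^2=x^3-432d .$$
Let $\cE_0$ be the family of the $E_d$ with $d$ sixth-power-free, ordered by $|d|$. Here the conjecture is still open.

\begin{conjecture}[Goldfeld for sextic twists]\label{conj:sextic}
For $r\in\{0,1\}$, the curves of analytic rank $r$ have density $1/2$ in $\cE_0$.
\end{conjecture}

\begin{remark}
Kriz and Li obtain each of the two ranks for at least $1/6$ of the fundamental discriminants $d$. Bhargava--Elkies--Shnidman \cite{BES}, using also the thesis of Ruth \cite{Rut}, show that at least $23.2\%$ of the curves $y^2=x^3+k$ have rank 0 and at least $41.1\%$ have 3-Selmer rank 1. These methods apply in congruence classes too, but in each class they leave a fixed share of the curves undecided.
\end{remark}

For $Y\ge1$ put
$$\cE_0(Y)=\{E_d\in\cE_0:\ D^3\mid d\text{ for some integer }D\ge Y\}.$$
This set has positive density $\asymp Y^{-2}$ in $\cE_0$. Our first main result is that on it the undecided share can be made as small as we wish.

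\begin{theorem}\label{thm:sextic}
For every $\varepsilon>0$ there is $Y_0$ such that, for $Y\ge Y_0$ and $r\in\{0,1\}$,
$$\liminf_{X\to\infty}\frac{\#\{E_d\in\cE_0(Y):|d|<X,\ s_2(E_d)=r\}}{\#\{E_d\in\cE_0(Y):|d|<X\}}\ \ge\ \frac12-\varepsilon .$$
By \eqref{eq:converse}, the same holds with $\ran$ in place of $s_2$.
\end{theorem}

Complex multiplication plays no role in the method. Let $\cE_1$ be the family of all elliptic curves $E_{A,B}:y^2=x^3+Ax+B$, where $A,B\in\Z$ and no prime $p$ satisfies $p^4\mid A$ and $p^6\mid B$. Order it by the height $H=\max(4|A|^3,27B^2)$. Let $\cE_1(Y)$ consist of the curves with $D^2\mid A$ and $D^3\mid B$ for some $D\ge Y$. It has density $\asymp Y^{-4}$.

\begin{theorem}\label{thm:all}
For every $\varepsilon>0$ there is $Y_0$ such that, for $Y\ge Y_0$ and $r\in\{0,1\}$, the curves with $s_2(E)=r$ have lower density at least $1/2-\varepsilon$ in $\cE_1(Y)$. By \eqref{eq:converse}, the same holds with $\ran$ in place of $s_2$.
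\end{theorem}

To our knowledge, neither family was previously known to contain sets of positive density on which the conjectured distribution holds to arbitrary accuracy.

\begin{remark}
We do not prove Conjecture \ref{conj:sextic}, which is the case $Y=1$, $\varepsilon=0$. The density of $\cE_i(Y)$ tends to 0 as $Y$ grows, and we give no explicit value for $Y_0$. The statements about $s_2$ do not use \eqref{eq:converse}. The statement about analytic rank 0 in Theorem \ref{thm:sextic} needs only \cite{BT1}, while those about analytic rank 1 rest on \cite{OAI}.
\end{remark}

\subsection{Selmer coranks of small twists}
Both theorems come from a result on quadratic twists in which the twist stays bounded and the curve goes to infinity. Let $\cF_1$ be the set of all nonsingular equations $E_{A,B}$ with $A,B\in\Z$, and let $\cF_0$ be the subset with $A=0$.

\begin{theorem}\label{thm:small}
For $\cF=\cF_0$ and for $\cF=\cF_1$,
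$$\lim_{Y\to\infty}\ \limsup_{X\to\infty}\ \frac{\#\{(E,D): E\in\cF,\ H(E)<X,\ 1\le D\le Y,\ s_2(E^{(D)})\ge2\}}{Y\cdot\#\{E\in\cF: H(E)<X\}}=0 .$$
\end{theorem}

Thus, for most $E$, the number of twists needed before coranks $\ge2$ become rare does not grow with the height of $E$.

\subsection{A by-product: the average rank}
By \eqref{eq:converse} and the theorem of Gross--Zagier and Kolyvagin, at least $1-2\varepsilon$ of the curves in $\cE_i(Y)$ satisfy the rank part of the Birch and Swinnerton-Dyer conjecture and have finite Tate--Shafarevich group. The other curves add little to the average rank.

\begin{corollary}\label{cor:average}
Let $i\in\{0,1\}$. The upper and lower limits of the average of $s_2$ over $\cE_i(Y)$ both tend to $1/2$ as $Y\to\infty$. In particular, the average Mordell--Weil rank in $\cE_i(Y)$ is at most $1/2+o(1)$.
\end{corollary}

\subsection{Comparison with previous methods}
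\begin{enumerate}
\item The arguments of \cite{KL}, \cite{BES}, \cite{Rut} and \cite{BS} use the average size of one finite group. They determine the rank only when that group is as small as possible. Our counting input is of the same kind, and we obtain it by the method of Bhargava--Shankar \cite{BS}, Ruth \cite{Rut} and Alp\"oge \cite{Alp}. The difference is that we also handle most curves whose 2-Selmer group is large.
\item Smith \cite{Smi22,Smi25} fixes the curve and lets the twisting primes grow, so that their Frobenius elements in governing fields can be equidistributed. The same is true of the work of Koymans--Smith \cite{KS} on cubic twists. Our twisting primes are fixed, so this input is not available. We do borrow from Smith the use of grids of twists and of differencing over cubes.
\item The description of twisted 2-Selmer groups by matrices over $\F_2$ goes back to Monsky and Swinnerton-Dyer \cite{SD}. We use it in the form provided by the quadratic spaces of Poonen--Rains \cite{PR} and Klagsbrun--Mazur--Rubin \cite{KMR}.
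\item For matrices with independent entries, Wood \cite{Woo} showed that randomness modulo $p$ governs the $p$-adic cokernel. In our matrices every entry may depend on all the others. We exploit instead the fact that binary carries have high degree, which is familiar from the non-classical polynomials of Tao--Ziegler \cite{TZ}.
\end{enumerate}

\subsection{Strategy of the proof}
Write $D=D_0p_1\cdots p_n$ and let the $p_i$ vary. We bound $s_2(E^{(D)})$ by the corank of a matrix $M$ over $\Z_2$ with a row and a column for each $p_i$. The reduction of $M$ computes the 2-Selmer group, and counting binary quartic forms shows that it behaves like a random alternating matrix.

About the higher digits of $M$ we know only that they are \emph{local}: the coefficient of $2^j$ in an entry is built from terms involving at most $j$ further primes. We show that this is enough. Whatever the higher digits are, they cannot cancel the carries produced by the random digit.

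\subsection{Structure of the paper}
Section \ref{sec:lifts} contains the theorem on random matrices and involves no arithmetic. We construct $M$ in \S\ref{sec:matrix} and prove the counting estimate in \S\ref{sec:count}. Theorem \ref{thm:small} is proved in \S\ref{sec:small}, and the other results are deduced in \S\ref{sec:families}.

\section{Local lifts of random matrices}\label{sec:lifts}

\subsection{Notations and conventions}
Put $[n]=\{1,\dots,n\}$. A bar denotes reduction modulo 2, and $M_{UV}$ is the submatrix with rows $U$ and columns $V$. The corank of a matrix over $\Z_2$ is taken over $\Q_2$. We write $e(x)=\exp(2\pi\sqrt{-1}\,x)$ for $x\in\Q_2/\Z_2$, and $\Ex$ for an average.

Fix integers $r\ge0$ and $L\ge1$, and let $n\ge 2L$. Put
$$I_1=\{1,\dots,L\},\qquad I_2=\{L+1,\dots,2L\},\qquad I=I_1\cup I_2 .$$
A matrix $M\in\Mat_{n+r}(\Z_2)$ is \emph{spread} if no nonzero vector of $\ker\bar M$ vanishes on $I_1$ or on $I_2$. It is \emph{bad} if it is spread and $\corank M\ge2$.

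\subsection{Main theorem}
Let $A=(A_{ij})$ be a uniformly random alternating $n\times n$ matrix over $\F_2$. We call $A_{ij}=A_{ji}$ the \emph{bit} with endpoints $i\ne j$.

\begin{definition}
A \emph{local lift} is a map $A\mapsto M\in\Mat_{n+r}(\Z_2)$ such that $\bar M$ is alternating, $\bar M_{[n][n]}=A$, and
\begin{equation}\label{eq:local}
M_{bc}=\sum_{S\subseteq[n]\setminus\{b,c\}}2^{|S|}M_{bc,S},
\end{equation}
where $M_{bc,S}\in\Z_2$ depends only on the bits with both endpoints in $S\cup\{b,c\}$.
\end{definition}

\begin{theorem}\label{thm:lift}
Let $\theta(n,r,L)$ be the supremum, over all local lifts, of the probability that $M$ is bad. Then $\theta(n,r,L)\to0$ as $n\to\infty$.
\end{theorem}

\subsection{An exponential sum}
Let $J$ be a finite set. For $l\in J$ define a function on $\F_2^J$ by $u_l(a)=1-(-1)^{a_l}\in\{0,2\}$. Let $\cR$ be the $\Z_2$-algebra of functions generated by the $u_l$. The squarefree monomials in the $u_l$ form a basis of $\cR$, and
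$$\cR/2\cR=\F_2[u_l:l\in J]/(u_l^2).$$
So $\cR$ is local, with maximal ideal $\fm=(2,u_l:l\in J)$.

For $\varphi\in\cR$ let $T(\varphi)$ be the symmetric matrix over $\F_2$ whose $(l,l)$ entry is the coefficient of $u_l$ in $\varphi$ and whose $(l,m)$ entry, for $l\ne m$, is the coefficient of $u_lu_m$.

\begin{lemma}\label{lem:sum}
For $k\ge2$ and $\delta>0$ there is $R=R(k,\delta)$, independent of $J$, such that
$$\rank T(\varphi)\ge R\quad\Longrightarrow\quad\big|\Ex_a\,e(\varphi(a)/2^{k+1})\big|\le\delta .$$
\end{lemma}

\begin{proof}
The characters $(-1)^{g\cdot a}=\prod_{g_l=1}(1-u_l)$ also form a basis of $\cR$. Write $\varphi=\sum_g\mu_g(-1)^{g\cdot a}$ with $\mu_g\in\Z_2$, and define multilinear forms over $\F_2$ by
$$T_k(h_1,\dots,h_k)=\sum_g\bar\mu_g\,(g\cdot h_1)\cdots(g\cdot h_k).$$
Then $T_2$ has matrix $T(\varphi)$, and $T_k(x,\dots,x,y)=T_2(x,y)$. The $k$-fold difference of $\varphi$ in the directions $h_1,\dots,h_k$ is congruent to $2^kT_k(h_1,\dots,h_k)$ modulo $2^{k+1}$. So $k$ applications of the Cauchy--Schwarz inequality give
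$$\big|\Ex_a\,e(\varphi(a)/2^{k+1})\big|^{2^k}\le\Ex_{h_1,\dots,h_k}(-1)^{T_k(h_1,\dots,h_k)} .$$

Suppose that the right side exceeds $\delta^{2^k}$. The partition rank of a multilinear form is bounded in terms of its bias and its order (\cite{BL}; see \cite{Jan} for polynomial bounds). That is, $T_k$ is a sum of $R'=O_{k,\delta}(1)$ products of two multilinear forms in complementary nonempty sets of variables.

Substitute $(x,\dots,x,y)$. In each product, the factor not involving $y$ becomes a polynomial in $x$ of degree less than $k$ that vanishes at $0$. By Warning's second theorem, the common zeros of these polynomials have density at least $2^{-kR'}$. They lie in the radical of $T_2$, so $\rank T_2\le kR'$.
\end{proof}

\subsection{The Schur complement}\label{sec:schur}
In this subsection and the next, fix a local lift and fix all bits with both endpoints in $[n]\setminus I$. Suppose we are given $J\subseteq U\subseteq[n]\setminus I$ such that $A_{UU}$ is invertible and its inverse $G$ satisfies
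$$G_{JJ}=0 .$$
Put $\Lambda=[n+r]\setminus U$, which contains $I$, and let
$$F=M_{\Lambda\Lambda}-M_{\Lambda U}M_{UU}^{-1}M_{U\Lambda}.$$
Let $\Xi\in\Mat_\Lambda(\Z_2)$ and $\langle\Xi,F\rangle=\sum\Xi_{bc}F_{bc}$. We view $\xi=\bar\Xi$ as a bilinear form on $\F_2^\Lambda$.

Choose $i\in I$ and put $I'=I\setminus\{i\}$. Regard $a=(A_{il})_{l\in J}$ as the variable, and all other bits as fixed. For $l\in J$, let $v_l\in\F_2^\Lambda$ be the $l$-th row of $G\bar M_{U\Lambda}$ at $a=0$. With $e_i$ the $i$-th basis vector, put
$$x_l=\xi(e_i,v_l),\qquad y_l=\xi(v_l,e_i).$$

\begin{lemma}\label{lem:schur}
Suppose $\xi_{ii}=0$. Then $\varphi=2\langle\Xi,F\rangle$ lies in $\cR$. The matrix $T=T(\varphi)$ has $T_{ll}=x_l+y_l$, and $T_{lm}=t_{lm}+t_{ml}$ for $l\ne m$, where
$$t_{lm}=g_{lm}x_l+h_{lm}x_m+g'_{lm}y_l+h'_{lm}y_m+c_{lm}\,\xi(v_l,v_m).$$
The constants $g_{lm},h_{lm},g'_{lm},h'_{lm},c_{lm}\in\F_2$ do not depend on any bit with an endpoint in $I'$.
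\end{lemma}

\begin{proof}
Put $\Omega=J\cup\{i\}$ and $K=U\setminus J$.

\emph{Step 1: the entries of $M$.} If a $\Z_2$-valued function depends on $t$ of the $a_l$, then $2^t$ times it lies in $\cR$. Modulo $2\cR$, the result is a constant times the product of the $t$ corresponding $u_l$. The function $M_{bc,S}$ can depend on $a_l$ only if $i,l\in S\cup\{b,c\}$. With $\nu=|\{b,c\}\cap\Omega|$, it follows from \eqref{eq:local} that
\begin{equation}\label{eq:entries}
2^{\nu-1}\big(M_{bc}-M_{bc}(0)\big)\in\cR .
\end{equation}
Modulo $2\cR$, only the sets $S\subseteq\Omega$ contribute to \eqref{eq:entries}. Each monomial that occurs is divisible by $u_l$ for all $l\in\{b,c\}\cap J$, and its coefficient depends only on bits with both endpoints in $\Omega\cup\{b,c\}$.

Write $M=M^0+\frac12Z$, where $M^0$ equals $M(0)$ on $\Omega\times\Omega$ and equals $M$ elsewhere. By \eqref{eq:entries}, $M^0$ and $Z$ have entries in $\cR$, and $M^0_{KK}$ is constant modulo $2\cR$. The matrix $Z$ is supported on $\Omega\times\Omega$ and vanishes at $a=0$. Modulo $2\cR$ and monomials of degree at least 3, its diagonal is zero and
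\begin{equation}\label{eq:Z}
Z_{il}\equiv u_l+\sum_{m\ne l}g_{lm}u_lu_m,\qquad Z_{li}\equiv u_l+\sum_{m\ne l}g'_{lm}u_lu_m,\qquad Z_{lm}\equiv c_{lm}u_lu_m .
\end{equation}
The linear terms come from $\bar M_{il}=\bar M_{li}=a_l$.

\emph{Step 2: the inverse.} Let $\tilde G$ be the inverse of $M^0_{UU}$ over $\cR$, extended by zero to a matrix of size $n+r$. We claim that $\tilde G_{JJ}\equiv0\pmod{2\cR}$.

Since $G_{JJ}=0$, we have $A_{KK}G_{KJ}=0$ and $A_{JK}G_{KJ}=1$. Let $\Gamma$ be a lift of $G_{KJ}$ to $\Z_2$. Then $M^0_{KK}\Gamma\equiv0\pmod{2\cR}$, and $M^0_{JK}\Gamma$ is invertible over $\cR$. The claim follows on multiplying the identity $\tilde G_{JJ}M^0_{JK}+\tilde G_{JK}M^0_{KK}=0$ by $\Gamma$.

So $G'=\frac12\tilde G_{\Omega\Omega}$ has entries in $\cR$. Its $i$-th row and column vanish.

\emph{Step 3: the Schur complement.} Let $F^0$ be the Schur complement of $M^0$. Let $V$ be the $[n+r]\times\Lambda$ matrix over $\cR$ with $V_{\Lambda\Lambda}=1$ and $(M^0V)_{U\Lambda}=0$. Define $W$ similarly by $W_{\Lambda\Lambda}=1$ and $(WM^0)_{\Lambda U}=0$. The analogue $V'$ of $V$ for $M$ satisfies $V'=V-\frac12\tilde GZV'$, and $F=WMV'=F^0+\frac12WZV'$. Hence
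$$2F=2F^0+W_{\Lambda\Omega}\,Z\,(1+G'Z)^{-1}\,V_{\Omega\Lambda}.$$
The entries of $G'Z$ lie in $\fm$, so $2F$ has entries in $\cR$.

Let $V_b$ be the $b$-th row of $V$ and $W_b$ the $b$-th column of $W$. Then $V_i=W_i=e_i$. By \eqref{eq:Z}, the quadratic part of $ZG'Z$ modulo $2\cR$ is supported at $(i,i)$. It contributes nothing to $\varphi$ modulo $2\cR$, because $\xi_{ii}=0$. So, modulo $2\cR$ and monomials of degree at least 3,
\begin{equation}\label{eq:phi}
\varphi\equiv\sum_{b,c\in\Omega}Z_{bc}\,\xi(W_b,V_c).
\end{equation}

For $l\in J$ we have $V_l\equiv W_l\equiv v_l\pmod\fm$, since $\bar M$ is symmetric. Let $\partial_m$ denote the coefficient of $u_m$ in $\cR/2\cR$. For $b\in K$, Step 1 shows that $\partial_mM^0_{bc}=0$ unless $c\in\{m,i\}$. Differentiating $(M^0V)_{U\Lambda}=0$ and using $G_{JJ}=0$, we get
$$\partial_mV_l\in h_{lm}v_m+\F_2e_i,\qquad h_{lm}=\sum_{b\in K}G_{lb}\,\partial_mM^0_{bm}.$$
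In the same way $\partial_mW_l\in h'_{lm}v_m+\F_2e_i$. Substitute these formulas and \eqref{eq:Z} into \eqref{eq:phi}. The multiples of $e_i$ again contribute nothing, and we obtain the stated matrix. The last assertion follows from Step 1.
\end{proof}

\subsection{The rank of the quadratic term}
Call $\xi$ \emph{admissible} if there is $i\in I$ with $\xi_{ii}=0$ such that $\xi+\xi^t$ is nonzero both on $\{i\}\times I'$ and on $I'\times I'$, where $I'=I\setminus\{i\}$.

\begin{proposition}\label{prop:fourier}
Fix $j\ge1$ and a bound for $|\Lambda|$. If $\xi=\bar\Xi$ is admissible, then
$$\Ex\,e\big(\langle\Xi,F\rangle/2^{j+1}\big)\to0\qquad\text{as }|J|\to\infty,$$
uniformly in all other data. The average is over the bits with an endpoint in $I$.
\end{proposition}

\begin{proof}
Take $i$ as in the definition. By Lemma \ref{lem:sum} with $k=j+1$, it suffices to show that for each $R$, the matrix $T$ of Lemma \ref{lem:schur} has rank at least $R-1$ with probability $1-o(1)$.

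Fix the bits, other than $a$, that have no endpoint in $I'$. This determines the constants in Lemma \ref{lem:schur} and the coordinates of the $v_l$ outside $I'$. By Ramsey's theorem there is $J'\subseteq J$, with $|J'|\to\infty$, on which these coordinates do not depend on $l$, and on which the constants attached to $(l,m)$ depend only on whether $l<m$.

For $i'\in I'$, the $i'$-th coordinate of $v_l$ is $\sum_{b\in U}G_{lb}A_{bi'}$, and $G$ is invertible. So the $v_l$, for $l\in J'$, are independent and uniform on a coset $\mathbb V$ of $\F_2^{I'}$. For $l<m$ in $J'$ we have $T_{ll}=z(v_l)$ and $T_{lm}=Q(v_l,v_m)$, where
$$z(v)=\xi(e_i,v)+\xi(v,e_i),\qquad Q(v,v')=\lambda(v)+\lambda'(v')+\gamma\,\xi(v,v')+\gamma'\xi(v',v).$$
Here $\lambda,\lambda'$ are fixed linear forms and $\gamma,\gamma'\in\F_2$.

We claim that one of the following holds:
\begin{enumerate}
\item $Q(v,v')\ne Q(v',v)$ for some $v,v'\in\mathbb V$;
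\item $Q(v,v)\ne z(v)$ for some $v\in\mathbb V$.
\end{enumerate}
Suppose (1) fails. The bilinear part of $Q(v,v')+Q(v',v)$ is $(\gamma+\gamma')(\xi+\xi^t)$. Since $\xi+\xi^t$ is nonzero on $I'\times I'$, we get $\gamma=\gamma'$. It follows that $\lambda+\lambda'$ is constant on $\mathbb V$, and hence so is $Q(v,v)$. But $z$ is not constant on $\mathbb V$, since $\xi+\xi^t$ is nonzero on $\{i\}\times I'$. So (2) holds.

With probability $1-o(1)$, the sequence $(v_l)_{l\in J'}$ contains every word of length $2R$ in the alphabet $\mathbb V$ as a subsequence. In case (1), find the word $vv'vv'\cdots$, and take the rows at the letters $v$ and the columns at the letters $v'$. In case (2), take the rows and columns at $R$ occurrences of $v$. Either way, we obtain an $R\times R$ submatrix of $T$ that is the sum of a unitriangular matrix and a matrix with all entries equal. Its rank is at least $R-1$.
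\end{proof}

\subsection{The proof of Theorem \ref{thm:lift}}
Let $A^\circ$ be the restriction of $A$ to $[n]\setminus I$. If $M$ is spread, then $\dim\ker\bar M\le L$, and so $\dim\ker A^\circ\le3L+r$. In that case $A^\circ$ has an invertible principal submatrix $A_{UU}$ that omits at most $3L+r$ indices.

Fix a large $N$. There are $n^{O(1)}$ possible sets $U$. Inversion permutes the invertible alternating matrices on $U$. By considering disjoint blocks of size $N$, we see that
$$\Pr\big(A_{UU}\text{ is invertible and its inverse has no zero principal block of size }N\big)\le(1-2^{-N^2})^{\lfloor|U|/N\rfloor}.$$
So, after discarding an event whose probability tends to 0 as $n\to\infty$, we may condition on $A^\circ$ and assume that we are in the situation of \S\ref{sec:schur}, with $|J|=N$ and $|\Lambda|\le5L+2r$. Below, $o(1)$ refers to $N\to\infty$.

The matrices $M$ and $F$ have the same corank, and restriction to $\Lambda$ identifies $\ker\bar M$ with $\ker\bar F$. In particular $\bar F$ determines whether $M$ is spread. Let $\sigma_j$ be the number of elementary divisors of $F$ that are divisible by $2^j$. Then $\sigma_1\ge\sigma_2\ge\dots\ge\corank M$.

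Consider a value $F_0$ of $F$ modulo $2^j$ for which $M$ is spread and $\sigma_j\ge2$. Choose $v,w\in\Z_2^\Lambda$ with $F_0v\equiv0$ and $w^tF_0\equiv0\pmod{2^j}$, and with $\bar v,\bar w$ distinct and nonzero. If $F\equiv F_0$ and $\sigma_{j+1}=\sigma_j$, the Smith normal form shows that $w^tFv\equiv0\pmod{2^{j+1}}$.

The vectors $\bar v,\bar w$ lie in $\ker\bar F$. They are therefore linearly independent on $I_1$, and also on $I_2$. Taking $i\in I_1$ with $\bar v_i\ne\bar w_i$, we see that $\xi=\bar w\bar v^t$ is admissible. Expand the condition $F\equiv F_0\pmod{2^j}$ in additive characters. This writes $1_{F\equiv F_0}\,e(w^tFv/2^{j+1})$ as an average of unimodular multiples of functions $e(\langle\Xi,F\rangle/2^{j+1})$ with $\bar\Xi=\xi$. By Proposition \ref{prop:fourier},
$$\Pr(F\equiv F_0,\ \sigma_{j+1}=\sigma_j)\le\tfrac12\Pr(F\equiv F_0)+o(1).$$

Let $\Phi_j=2^{\sigma_j}$ if $M$ is spread and $\sigma_j\ge2$, and let $\Phi_j=0$ otherwise. Summing over the boundedly many $F_0$ gives $\Ex\Phi_{j+1}\le\frac34\Ex\Phi_j+o(1)$. Since $\Phi_1\le2^L$, the probability that $M$ is bad is at most $2^L(3/4)^{k-1}+o(1)$ for every fixed $k$. Now let $n$, then $N$, then $k$ tend to infinity. \qed

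\subsection{Quasirandom systems}
A \emph{local system} consists of finite nonempty sets $\cP_1,\dots,\cP_n$ and a map $M:\prod\cP_i\to\Mat_{n+r}(\Z_2)$ with two properties. The matrix $\bar M$ is alternating, and \eqref{eq:local} holds with $M_{bc,S}$ depending only on the coordinates $p_i$ for $i\in(S\cup\{b,c\})\cap[n]$.

For distinct $i,j\in[n]$, the entry $\bar M_{ij}$ is then a function on $\cP_i\times\cP_j$. Put $\epsilon_{pq}=(-1)^{\bar M_{ij}(p,q)}$. The system is \emph{$\eta$-quasirandom} if, for all $i\ne j$,
\begin{equation}\label{eq:c4}
\Ex_{p,p'\in\cP_i}\,\Ex_{q,q'\in\cP_j}\ \epsilon_{pq}\epsilon_{p'q}\epsilon_{pq'}\epsilon_{p'q'}\le\eta .
\end{equation}

\begin{corollary}\label{cor:quasi}
Given $n,r,L$ and $\varepsilon>0$, there is $\eta>0$ such that in every $\eta$-quasirandom local system, $M$ is bad on at most a proportion $\theta(n,r,L)+\varepsilon$ of $\prod\cP_i$.
\end{corollary}

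\begin{proof}
Suppose there are counterexamples with $\eta\to0$. In each one, choose independent uniform points $(p_1^{(m)},\dots,p_n^{(m)})$ for $m=1,2,\dots$. To a tuple $(m_1,\dots,m_k)$ of $k\le n$ distinct positive integers, attach the list of all values
$$M_{bc,S}\big(p_{i_1}^{(m_1)},\dots,p_{i_k}^{(m_k)}\big),\qquad (S\cup\{b,c\})\cap[n]=\{i_1<\dots<i_k\}.$$
This random array takes values in a compact metric space, and its law is invariant under permutations of the positive integers. Pass to a weak limit along a subsequence. In the limit, form $M$ by \eqref{eq:local}, using $m=i$ for the $i$-th coordinate. The bad matrices form a closed set, so $M$ is bad with probability at least $\theta(n,r,L)+\varepsilon$.

By the Aldous--Hoover theorem \cite[Theorem 7.22]{Kal}, the limit array can be realized with independent uniform variables $\zeta_S$, indexed by the finite sets of positive integers. Its entry at $(m_1,\dots,m_k)$ is a fixed measurable function of the $\zeta_S$ with $S\subseteq\{m_1,\dots,m_k\}$.

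For $i<j$ in $[n]$, let $\psi(\zeta_i,\zeta_j)$ be the conditional expectation of $(-1)^{\bar M_{ij}}$ given $\zeta_\emptyset,\zeta_i,\zeta_j$. We suppress $\zeta_\emptyset$ from the notation. The limit of \eqref{eq:c4} reads
$$\Ex_{\zeta_\emptyset,x,x'}\big(\Ex_y\,\psi(x,y)\psi(x',y)\big)^2=0 ,$$
so $\psi=0$ almost everywhere.

Thus, given $\zeta_\emptyset$ and the $\zeta_i$, the entries $A_{ij}=\bar M_{ij}$ are independent fair bits. We may then generate $\zeta_{ij}$ as follows. Draw $\zeta_{ij}^0$ and $\zeta_{ij}^1$ from its conditional laws given $A_{ij}=0$ and $A_{ij}=1$, and let an independent fair bit $A_{ij}$ select one of them. Conditionally on everything except these bits, $A\mapsto M$ is almost surely a local lift. So $M$ is bad with probability at most $\theta(n,r,L)$, a contradiction.
\end{proof}

\section{The Selmer matrix}\label{sec:matrix}

Let $E/\Q$ be an elliptic curve with $E(\Q)[2]=0$. Let $S_0$ be a finite set of places containing $2$ and $\infty$. Assume that at each prime outside $S_0$, the geometric component group of the N\'eron model has odd order. Let $\cP=\cP_1\sqcup\dots\sqcup\cP_n$ be a finite set of primes outside $S_0$, with each $\cP_i$ nonempty, such that:
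\begin{enumerate}
\item $E$ has good reduction at each $p\in\cP$, and $|E(\F_p)[2]|=2$;
\item for $v\in S_0$, each $\cP_i$ lies in one class of $\Q_v^\times/\Q_v^{\times2}$.
\end{enumerate}
For $x=(p_1,\dots,p_n)\in\prod\cP_i$, write $E^x=E^{(p_1\cdots p_n)}$.

At a place $v\notin\cP$, the Kummer image of $E^x$ in $H^1(\Q_v,E[2])$ does not depend on $x$. This is clear for $v\in S_0$. At the other places it is the unramified subgroup, by the assumption on component groups. Let $\Sel^\cP\subseteq H^1(\Q,E[2])$ be the group cut out by these conditions, with no condition at $\cP$. Let $\Sel^0$ be its subgroup of classes unramified at $\cP$, and put $r=\dim\Sel^0$.

\subsection{Local coordinates}
Let $R$ be the ring of functions $\prod\cP_i\to\Z_2$ of the form $\sum_{S\subseteq[n]}2^{|S|}f_S$, where $f_S$ is $\Z_2$-valued and depends only on $(p_i)_{i\in S}$. It is a finite local $\Z_2$-algebra with residue field $\F_2$. Let $\fm$ now denote its maximal ideal.

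Let $\chi_p$ be the character of $\Q(\sqrt p)$. For $g\in G_\Q$, the function $x\mapsto\prod_i\chi_{p_i}(g)$ lies in $R$, because each factor is odd and depends on one coordinate. This defines a character $\chi:G_\Q\to R^\times$.

Let $T$ be the 2-adic Tate module of $E$. For an $R$-module $N$, let $G_\Q$ act on $T\otimes_{\Z_2}N$ through $T$ and $\chi$. If $N=\Z_2$, with $R$ acting by evaluation at $x$, this is the Tate module of $E^x$. If $N=\F_2$, it is $E[2]$.

For $p\in\cP$ choose a Frobenius element $\sigma$ and a generator $\tau$ of tame inertia. Choose a basis of $T$ in which
$$\sigma=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}\equiv\begin{pmatrix}1&1\\0&1\end{pmatrix}\pmod 2 .$$
For a cocycle $z$ with values in $T\otimes N=N^2$, put
$$t_p(z)=z(\tau)_1,\qquad f_p(z)=(1-\chi(\sigma)\delta)\,z(\sigma)_1+\chi(\sigma)\beta\,z(\sigma)_2-\Big(\frac{1+p}2-\chi(\sigma)\frac{\alpha+\delta}2\Big)z(\tau)_1 .$$
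All the coefficients lie in $R$.

\begin{lemma}\label{lem:coordinates}
Let $z$ be a cocycle of $G_{\Q_p}$ with values in the Tate module of $E^x$. If $p$ does not occur in $x$, then $t_p(z)=0$. If $p$ occurs in $x$, then $f_p(z)=0$.
\end{lemma}

\begin{proof}
In the first case $E^x$ has good reduction at $p$. The class of $z$ is torsion, so $z$ vanishes on inertia. In the second case $\tau$ acts by $-1$, and the relation $\sigma\tau=\tau^p\sigma$ gives
$$2z(\sigma)=(1-\chi(\sigma)\sigma)\,z(\tau).$$
Multiply by the first row of the adjugate of $1-\chi(\sigma)\sigma$. The determinant of this matrix is $1+p-\chi(\sigma)(\alpha+\delta)$, so we obtain $2f_p(z)=0$.
\end{proof}

\subsection{The matrix modulo 2}
For $N=\F_2$, the pair $(t_p,f_p)$ identifies $H^1(\Q_p,E[2])$ with $\F_2^2$. By Lemma \ref{lem:coordinates}, the Kummer image of $E^x$ is the line $f_p=0$ if $p$ occurs in $x$. The unramified subgroup is the line $t_p=0$.

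The local Tate pairings come from quadratic forms $q_v$ on $H^1(\Q_v,E[2])$. These vanish on the Kummer images, and their sum vanishes on global classes \cite[\S4]{PR}. They are unchanged by quadratic twist \cite[Lemma 5.2]{KMR}. Hence $q_p=t_pf_p$. Writing $t,f:\Sel^\cP\to\F_2^\cP$ for the two coordinate maps, we get $t(z)\cdot f(z)=0$.

So the form $(z,z')\mapsto t(z)\cdot f(z')$ is alternating. It vanishes for $z\in\Sel^0=\ker t$, and thus descends to $t(\Sel^\cP)$. Extend it to an alternating matrix $\sA$ on $\F_2^\cP$.

By Poitou--Tate duality, $t(\Sel^\cP)$ and $f(\Sel^0)$ are orthogonal complements. Therefore $f(z)-\sA t(z)\in f(\Sel^0)$ for all $z\in\Sel^\cP$. Identify $\Sel^0$ with $\F_2^r$, and let $\sB$ be the $\cP\times r$ matrix of $f$ on $\Sel^0$. We can choose a linear projection $\ell=(\ell_1,\dots,\ell_r):\Sel^\cP\to\Sel^0$ such that
\begin{equation}\label{eq:mod2}
f=\sA t+\sB\ell,\qquad 0=\sB^t\,t\qquad\text{on }\Sel^\cP .
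\end{equation}
The map $(t,\ell)$ identifies $\Sel^\cP$ with $\ker\sB^t\oplus\F_2^r$.

\subsection{The 2-adic lift}

\begin{proposition}\label{prop:matrix}
There is a local system $M:\prod\cP_i\to\Mat_{n+r}(\Z_2)$ such that, for $x=(p_1,\dots,p_n)$:
\begin{enumerate}
\item $\bar M(x)$ is the principal submatrix of $\left(\begin{smallmatrix}\sA&\sB\\ \sB^t&0\end{smallmatrix}\right)$ on $p_1,\dots,p_n$ and the last $r$ indices;
\item $(t_{p_1},\dots,t_{p_n},\ell)$ identifies $\Sel_2(E^x)$ with $\ker\bar M(x)$;
\item $s_2(E^x)\le\corank M(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each place $v\notin\cP$ we define a group $H_v$, on which $\chi$ takes values in $\{\pm1\}$, and a module $Z_v$ of cocycles $H_v\to T\otimes\chi$.
\begin{itemize}
\item For $v\in S_0$, let $H_v$ be the decomposition group. Let $Z_v$ consist of the cocycles whose class lies in the 2-adic Kummer image of $E^x(\Q_v)$.
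\item For $v\notin S_0$, let $H_v$ be the inertia group. Let $Z_v$ consist of the coboundaries.
\end{itemize}
In both cases the quotient of the continuous 1-cochains by $Z_v$ is torsion-free. In the first case this holds because the cokernel of the Kummer map is the Tate module of $H^1(\Q_v,E^x)$. In the second it holds because the torsion of $H^1(H_v,T)$ is the 2-part of the component group.

Choose $g_0\in G_\Q$ acting on $E[2]$ with order 3. For a finitely generated $R$-module $N$, the element $g_0-1$ is invertible on $T\otimes N$. So each class in $H^1(\Q,T\otimes N)$ contains a unique cocycle with $z(g_0)=0$. For finite $N$, let $\cZ(N)$ be the module of these cocycles that satisfy $z|_{H_v}\in Z_v\otimes N$ for all $v\notin\cP$. It is finite, and $\cZ(\F_2)=\Sel^\cP$.

By the torsion-freeness above, the $R$-linear functor $\cZ$ is left exact. It is therefore of the form $\cZ(N)=\Hom_{R,\mathrm{cont}}(\cD,N)$ for a profinite $R$-module $\cD$. The elements of $\cD$ are the natural linear maps $\cZ(N)\to N$, so $t_p,f_p\in\cD$. The space $\cD/\fm\cD$ is dual to $\Sel^\cP$.

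Lift $\ell_1,\dots,\ell_r$ to $\cD$. By Nakayama's lemma, these elements and the $t_p$ generate $\cD$. The identities \eqref{eq:mod2} hold in $\cD/\fm\cD$. Hence there is a square matrix $\mathsf M$ over $R$ such that, in $\cD$,
\begin{equation}\label{eq:lifted}
\begin{pmatrix}f\\0\end{pmatrix}=\mathsf M\begin{pmatrix}t\\ \ell\end{pmatrix},\qquad\text{with}\quad \mathsf M\equiv\begin{pmatrix}\sA&\sB\\ \sB^t&0\end{pmatrix}\pmod\fm .
\end{equation}
Let $M(x)$ be the principal submatrix of $\mathsf M$ on $p_1,\dots,p_n$ and the last $r$ indices, evaluated at $x$. The choice of the entry of $\mathsf M$ that gives $M_{bc}(x)$ depends only on the coordinates of $x$ in $\{b,c\}$. So the definition of $R$ gives \eqref{eq:local}. Part (1) is clear, and (2) follows from \eqref{eq:mod2} and the description of the Kummer images at $\cP$.

For (3), the compact Selmer group $\varprojlim\Sel_{2^k}(E^x)$ has rank $s_2(E^x)$. Its cocycles satisfy the conditions $Z_v$. For $v\notin S_0$ this is because their local classes are torsion. So this group embeds in $\Hom_R(\cD,\Z_2)$, where $R$ acts on $\Z_2$ by evaluation at $x$. By Lemma \ref{lem:coordinates}, its elements kill $t_p$ for $p$ not in $x$, and kill $f_p$ for $p$ in $x$. By \eqref{eq:lifted}, the map $(t_{p_1},\dots,t_{p_n},\ell)$ embeds it in $\ker M(x)$.
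\end{proof}

\section{Counting cohomology classes}\label{sec:count}

Let $\cF$ be $\cF_0$ or $\cF_1$. Let $\mathcal B$ be the corresponding affine line or plane of coefficients, and put $\kappa=3$ or $5$ respectively. Then $\cF$ has $\asymp X^{\kappa/6}$ members of height less than $X$.

Let $S$ be a finite set of primes containing 2 and 3. A \emph{cell of level $S$} is a subset $\cC\subseteq\cF$ defined by conditions $(A,B)\in\cC_p$ for $p\in S$. Here $\cC_p\subseteq\mathcal B(\Z_p)$ is a nonempty compact open set on which the discriminant $\Delta$ does not vanish. We take it so small that the following are constant on it: the pair $(A,B)$ modulo $p$, the $G_{\Q_p}$-module $E[2]$ (through a continuous labelling of the roots), and the Kummer images of all quadratic twists over $\Q_p$.

Finitely many disjoint cells of level $S$ cover $\cF$ up to a set of arbitrarily small density. If all prime factors of $D$ lie in $S$, then $(A,B)\mapsto(D^2A,D^3B)$ maps a cell bijectively to a cell.

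The next estimate follows the method of \cite{BS} for $\cF_1$ and of \cite{Rut,Alp} for $\cF_0$. We include the argument because we need arbitrary local classes, not only Kummer classes.

\begin{proposition}\label{prop:count}
There is an absolute constant $C$ with the following property. Let $\cC$ be a cell of level $S$, and fix $c_p\in H^1(\Q_p,E[2])$ for $p\in S$. For $E\in\cC$, count the nonzero $z\in H^1(\Q,E[2])$ that restrict to $c_p$ at each $p\in S$ and to a Kummer class at every other place. When $\cC$ is ordered by height, the upper limit of the average of this number is at most
$$C\prod_{p\in S}|E(\Q_p)[2]|^{-1}.$$
\end{proposition}

\begin{proof}
\emph{Orbits.} Let $G=\mathrm{PGL}_2$ act on the space $V$ of binary quartic forms, with invariants $I,J$. The forms with $(I,J)=(-3A,-27B)$ make up one geometric orbit, with stabilizer $E_{A,B}[2]$. Kummer classes correspond to soluble orbits. For $p\ge5$, a soluble orbit over $\Q_p$ with integral invariants meets $V(\Z_p)$. See \cite[\S3]{BS}.

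Kummer classes have trivial image in $H^1(\Q_v,G)\subseteq\mathrm{Br}(\Q_v)$. So all the classes $z$ to be counted have the same image in $H^1(\Q,G)$, and this image is split outside $S$. Twist $(G,V)$ by it to get $(G',V')$. The classes $z$ then correspond to distinct $G'(\Q)$-orbits on $V'(\Q)$, with the same invariants and stabilizers \cite{BGW}. At places outside $S$ we identify $(G',V')$ with $(G,V)$, compatibly with an integral model at almost all primes.

Let $\mathcal Y$ be $V'$ if $\cF=\cF_1$, and the quadric cone $I=0$ in $V'$ if $\cF=\cF_0$. Give it the invariant form $\omega=dv$ or $dv/dI$ respectively. Give $G'$ the Tamagawa measure. We obtain both forms by twisting the standard ones. Along the action map, $\omega$ pulls back to a fixed rational multiple of the product of the forms on $G'$ and $\mathcal B$ \cite[\S3.4]{BS}.

\emph{Weights.} We choose functions $\phi_v\ge0$ on $V'(\Q_v)$ such that $\int_{G'(\Q_v)}\phi_v(g^{-1}f)\,dg\ge1$ on the relevant orbits.

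For $p\notin S$, take the indicator function of $V(\Z_p)$ divided by $\vol G(\Z_p)$. Its integral over $\mathcal Y(\Q_p)$ is $1+O(p^{-2})$.

For $p\in S$, the orbits of class $c_p$ over $\cC_p$ form an open subset of $\mathcal Y(\Q_p)$. Take the indicator function of a compact open part of it that meets each of these orbits, and divide by its orbital integral. This gives a locally constant $\phi_p$ with orbital integrals equal to 1. By the pullback formula,
$$\prod_{p\in S}\int_{\mathcal Y(\Q_p)}\phi_p\,|\omega|\ \ll\ \prod_{p\in S}\frac{\vol(\cC_p)}{|E(\Q_p)[2]|},$$
with an absolute implied constant.

The real orbits with $1/2\le H\le1$ have representatives in a compact set not containing 0. So one smooth function $\phi_\infty$, compactly supported away from 0, serves for all of them.

Put $\lambda=X^{1/6}$ and $\phi(f)=\phi_\infty(f/\lambda)\prod_p\phi_p(f)$. By unfolding, the number of pairs $(E,z)$ with $X/2\le H(E)<X$ is at most
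\begin{equation}\label{eq:unfold}
4\int_{G'(\Q)\backslash G'(\mathbb A)}\ \sum_{f}\phi(g^{-1}f)\,dg ,
\end{equation}
where $f$ runs over the points of $\mathcal Y(\Q)$ that represent nonzero classes.

\emph{Counting.} For $g$ in a compact set, the sum over all $f\in\mathcal Y(\Q)$ is
$$\lambda^\kappa\prod_v\int_{\mathcal Y(\Q_v)}\phi_v\,|\omega|+O(\lambda^{\kappa-c})$$
for some absolute $c>0$. For $\cF_1$ this is Poisson summation. For $\cF_0$ it is the circle method for a nondegenerate quadratic form in five variables (see \cite{HB,Rut,Alp}). The implied constant may depend on the cell, and it grows at most polynomially with $g_\infty$. If $G'$ is not split, the quotient in \eqref{eq:unfold} is compact and this suffices.

Suppose $G'$ is split. Use a Siegel set with torus coordinate $t\gg1$ and measure $t^{-2}\,d^\times t$. For small $\delta>0$, the asymptotic formula covers the range $t\le\lambda^\delta$. In the remaining range, the coefficients $f_0,\dots,f_4$ of $f$ lie in a fixed lattice and satisfy $f_j\ll\lambda t^{2j-4}$. Since $z\ne0$, the form has no rational root. So $f_0f_4\ne0$, which forces $\lambda t^{-4}\gg1$. There are $O(\lambda^5)$ such forms. On the cone $12f_0f_4=3f_1f_3-f_2^2$ there are $O(\lambda^{3+\delta})$, by choosing $f_1,f_2,f_3$ and using the divisor bound. So the range $t>\lambda^\delta$ contributes $O(\lambda^{\kappa-\delta})$.

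The Tamagawa number of $G'$ is 2. Hence, for large $X$, \eqref{eq:unfold} is at most an absolute constant times $X^{\kappa/6}\prod_{p\in S}\vol(\cC_p)/|E(\Q_p)[2]|$. Sum over dyadic ranges. The number of curves in $\cC$ of height less than $X$ is asymptotic to an absolute constant times $X^{\kappa/6}\prod_{p\in S}\vol(\cC_p)$, and the proposition follows.
\end{proof}

\section{Selmer coranks of small twists}\label{sec:small}

\subsection{Grids}
Fix $P\ge3$ and $n\ge1$. A \emph{grid} is a set of integers
$$\{D_0p_1\cdots p_n: p_i\in\cP_i\},$$
where $D_0\ge1$ and the $\cP_i$ are disjoint sets of primes that exceed $P$ and do not divide $D_0$. We require each $\cP_i$ to lie in one class of $\Q_\ell^\times/\Q_\ell^{\times2}$ for every prime $\ell\le P$ and every prime $\ell\mid D_0$.

\begin{lemma}\label{lem:grids}
Fix $P,n,N$. Let $\cU$ be a set of primes in $(\exp\sqrt{\log Y},Y]$ with $\sum_{p\in\cU}1/p\ge\frac1{20}\log\log Y$. Then all but $o(Y)$ of the positive integers $D\le Y$ are covered by disjoint grids in $[1,2Y]$ with $\cP_i\subseteq\cU$ and $|\cP_i|\ge N$. The bound is uniform in $\cU$.
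\end{lemma}

\begin{proof}
Call an interval $(2^{k/n},2^{(k+1)/n}]$, with $k\in\Z$, \emph{useful} for $D$ if it contains exactly one prime factor of $D$, counted with multiplicity, and this prime lies in $\cU$.

By the Tur\'an--Kubilius inequality, all but $o(Y)$ of the $D\le Y$ have at least $n$ prime factors in $\cU$ and at most $2\log\log Y$ in all. Only $O(Y/\sqrt{\log Y})$ of them are divisible by a product $pp'$ of primes with $p\in\cU$ and $p/2\le p'\le2p$. So we may assume that $D$ has at least $n$ useful intervals.

Write $D=D_0p_1\cdots p_n$, with the $p_i$ in the first $n$ useful intervals. Let $\cP_i$ consist of the primes of $\cU$ in the same interval as $p_i$ and in the same square classes at all $\ell\le P$ and $\ell\mid D_0$. The resulting grid lies in $[1,2Y]$. Each of its members has the same useful intervals and gives the same grid, so distinct grids are disjoint.

The integer $D/p_i$ and the interval containing $p_i$ determine $D_0$. There are $O(\log Y)$ intervals, and at most $Y\exp(-\sqrt{\log Y})$ values of $D/p_i$. For each choice there are $O(\log^2Y)$ combinations of square classes. So only $O(NY\log^3Y\exp(-\sqrt{\log Y}))=o(Y)$ of the integers $D$ have some $|\cP_i|<N$.
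\end{proof}

\subsection{The proof of Theorem \ref{thm:small}}
Let $\varepsilon>0$. Call $E\in\cF$ \emph{tame} if $E(\Q)[2]=0$ and, for all primes $\ell>P$, we have $\ell^3\nmid B$ (for $\cF_0$) or $\ell^2\nmid\Delta$ (for $\cF_1$). At such $\ell$ the reduction type is $\mathrm I_0$, $\mathrm I_1$, $\mathrm{II}$ or $\mathrm{IV}$, so the component group has odd order. Choose $P$ so that the curves that are not tame have upper density less than $\varepsilon$. This is elementary for $\cF_0$, and follows from \cite[Proposition 3.16]{BS} for $\cF_1$.

With $C$ as in Proposition \ref{prop:count}, make the following choices in order.
\begin{itemize}
\item Choose $L$ with $4C\cdot2^{-L}<\varepsilon$.
\item By Theorem \ref{thm:lift}, choose $n$ with $\theta(n,r,L)<\varepsilon$ for all $r\le L$.
\item Choose $\eta$ as in Corollary \ref{cor:quasi}, for all $r\le L$.
\item Choose $N$ with $(8C+1)/N<\varepsilon(2^{-L}\eta)^4$.
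\end{itemize}

Let $Y$ be large, and let $S$ be the set of primes up to $Y$. For a cell $\cC$ of level $S$, let $\cU$ be the set of primes $p\in(\exp\sqrt{\log Y},Y]$ such that $p\nmid\Delta$ and $x^3+Ax+B$ has exactly one root modulo $p$.

In either family, a prime $p\equiv2\pmod3$ in this range lies in $\cU$ for at least a third of the coefficients modulo $p$, and different primes are independent. By Chebyshev's inequality, we can cover all but density $\varepsilon$ of $\cF$ by finitely many disjoint cells for which $\cU$ satisfies the hypothesis of Lemma \ref{lem:grids}.

Fix such a cell $\cC$ and one of the grids that the lemma provides. It suffices to show that, as $X\to\infty$, the pairs $(E,D)$ with $E$ tame and $s_2(E^{(D)})\ge2$ form a proportion $O(\varepsilon)$ of the product of $\cC$ and the grid.

For tame $E\in\cC$, apply \S\ref{sec:matrix} to $E^{(D_0)}$, where $S_0$ consists of $\infty$, the primes up to $P$, and the primes dividing $D_0$. We obtain an integer $r$ and a local system $M$. We estimate their properties by applying Proposition \ref{prop:count} to the twist of $\cC$ by a member $D$ of the grid. A Kummer image at $p$ has $|E(\Q_p)[2]|$ elements if $p$ is odd, and twice as many if $p=2$. All averages over $E$ below are upper limits.

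\emph{The size of $r$.} The average of $|\Sel^0|-1$ is at most $2C$. So $r\le L$ outside a proportion $\varepsilon$ of the curves.

\emph{Spreading.} By Proposition \ref{prop:matrix}(2), a nonzero vector of $\ker\bar M(x)$ that vanishes on $I_1$ or $I_2$ gives a nonzero class in $\Sel_2(E^{(D)})$ that is trivial at $L$ specified primes of $\cP$. For each $D$, the average number of these vectors is at most $4C\cdot2^{-L}$. So $M(x)$ is spread outside a proportion $\varepsilon$ of the pairs.

\emph{Quasirandomness.} Fix $i\ne j$, and write $\sB_p$ for the $p$-th row of $\sB$. Put
$$\gamma_{ij}=\Ex_{p,p'\in\cP_i}\,1_{\sB_p=\sB_{p'}}\,\big|\Ex_{q\in\cP_j}\,\epsilon_{pq}\epsilon_{p'q}\big|^2 .$$
Suppose that $p\ne p'$ and $\sB_p=\sB_{p'}$. Then there is $z\in\Sel^\cP$ with $\ell(z)=0$ and with $t(z)$ supported exactly on $\{p,p'\}$. By \eqref{eq:mod2}, $\epsilon_{pq}\epsilon_{p'q}=(-1)^{f_q(z)}$. So the term $(p,p')$ of $\gamma_{ij}$ is at most
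$$\sum_z\big|\Ex_{q\in\cP_j}(-1)^{f_q(z)}\big|^2,$$
where $z$ runs over the nonzero classes of $\Sel^\cP$ that are unramified at $\cP\setminus\{p,p'\}$.

The summand depends only on the local classes of $z$. Its mean over all permitted local classes is $1/|\cP_j|$. By Proposition \ref{prop:count}, the sum has average at most $8C/N$ over $E$. Adding the terms with $p=p'$, we find that $\gamma_{ij}$ has average at most $(8C+1)/N$. After replacing $N$ by $n^2N$ at the outset, we conclude that $\gamma_{ij}\le(2^{-L}\eta)^4$ for all $i\ne j$, outside a proportion $\varepsilon$ of the curves.

Let $\alpha$ and $\beta$ be functions bounded by 1. Split $\cP_i$ according to the value of $\sB_p$, and use the Cauchy--Schwarz inequality twice. This gives
$$\big|\Ex_{p,q}\,\alpha(p)\beta(q)\,\epsilon_{pq}\big|\le2^r\gamma_{ij}^{1/4}.$$
For fixed $p'$ and $q'$, the average in \eqref{eq:c4} has this form. So if $r\le L$ and the bounds on the $\gamma_{ij}$ hold, the system is $\eta$-quasirandom.

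For such curves, Corollary \ref{cor:quasi} shows that $M(x)$ is bad on at most a proportion $2\varepsilon$ of the grid. If $M(x)$ is spread and not bad, then $s_2(E^{(D)})\le1$ by Proposition \ref{prop:matrix}(3). \qed

\section{The sextic twists family and the family of all curves}\label{sec:families}

Let $\cE$ be $\cE_0$ or $\cE_1$. It is a subset of positive density of the corresponding $\cF$. Each member of $\cE(Y)$ is uniquely of the form $E^{(D)}$, with $E\in\cE\setminus\cE(2)$ and $D\ge Y$ squarefree. Every such pair occurs, and $H(E^{(D)})=D^6H(E)$. So $\cE(Y)$ has density $\asymp Y^{1-\kappa}$.

\begin{lemma}\label{lem:atmostone}
The upper density in $\cE(Y)$ of the curves with $s_2\ge2$ tends to 0 as $Y\to\infty$.
\end{lemma}

\begin{proof}
Let $\varepsilon(Y)$ be the upper limit in Theorem \ref{thm:small}. Consider the curves $E^{(D)}$ of height less than $X$ with $Y'\le D<2Y'$. They have $H(E)<X/Y'^6$. So the number of them with $s_2\ge2$ is $\ll(\varepsilon(2Y')+o(1))\,Y'^{1-\kappa}X^{\kappa/6}$ as $X\to\infty$. It is also $\ll Y'^{1-\kappa}X^{\kappa/6}$, uniformly in $Y'$. Summing over $Y'=2^kY$ by dominated convergence, we find that the upper density in $\cE(Y)$ is $\ll\sup_{Y'\ge Y}\varepsilon(Y')$.
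\end{proof}

\subsection{Root numbers}
We use the formulas for local root numbers in \cite{Roh}.

\begin{lemma}\label{lem:root0}
For every $Y$, the root number has mean 0 on $\cE_0(Y)$.
\end{lemma}

\begin{proof}
For $p\ge5$, the local root number of $E_d$ is $\big(\frac{-1}p\big)$ if $\ord_pd$ is odd, $\big(\frac{-3}p\big)$ if $\ord_pd\in\{2,4\}$, and 1 if $p\nmid d$. Let $d^\circ$ be the prime-to-6 part of $d$, with the sign of $d$. Let $\chi_{-4}$ be the nontrivial character modulo 4. The factors with $\ord_pd$ odd have product $\chi_{-4}(|d^\circ|)=\sign(d)\chi_{-4}(d^\circ)$.

So $w(E_d)=\sign(d)\rho(d)$, where $\rho(d)$ depends only on the classes of $d$ modulo sixth powers in $\Q_2^\times$ and $\Q_3^\times$, and on the valuations $\ord_pd$ that are at least 2. Outside a set of arbitrarily small density, both $\rho$ and the indicator function of $\cE_0(Y)$ agree with periodic functions of $d$. The product of $\sign(d)$ and a periodic function has mean 0.
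\end{proof}

\begin{lemma}\label{lem:root1}
The upper and lower limits of the mean of the root number on $\cE_1(Y)$ tend to 0 as $Y\to\infty$.
\end{lemma}

\begin{proof}
As in Lemma \ref{lem:atmostone}, it suffices to treat one range $Y'\le D<2Y'$. Fix large $P$ and $N$. Apply Lemma \ref{lem:grids} at $2Y'$, with $n=1$ and with $\cU$ the set of all primes in the allowed interval. This reduces us to a grid $\{D_0p:p\in\cP_1\}$ with $|\cP_1|\ge N$ and $D_0$ squarefree.

Let $E$ be tame, and let $p,p'\in\cP_1$ not divide $\Delta$. The curves $E^{(D_0p)}$ and $E^{(D_0p')}$ have the same local root numbers at $\infty$, at $\ell\le P$ and at $\ell\mid D_0$. Their factors $\big(\frac{-1}{p}\big)$ at $p$ and $\big(\frac{-1}{p'}\big)$ at $p'$ are also equal. Every other bad prime $\ell$ is multiplicative with $\ord_\ell\Delta=1$. There the local root numbers differ by the Hilbert symbol $(pp',\Delta)_\ell$. By Hilbert reciprocity,
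$$w(E^{(D_0p)})=\pm\Big(\frac{\Delta}{p}\Big),$$
with a sign that does not depend on $p$.

As $E$ varies in $\cF_1$, the symbols $\big(\frac\Delta p\big)$ have mean 0. They are asymptotically independent of each other and of the conditions $H(E^{(D_0p)})<X$. So their sum over those $p\in\cP_1$ that satisfy the height and range conditions has mean square $O(|\cP_1|)$.

By the Cauchy--Schwarz inequality, the tame curves contribute $O(N^{-1/2})$ to the mean. The pairs with $p\mid\Delta$ are negligible as $Y\to\infty$. The curves that are not tame are negligible as $P\to\infty$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{thm:sextic} and \ref{thm:all}]
Monsky \cite{Mon} proved that $(-1)^{s_2(E)}=w(E)$ for all $E/\Q$. By Lemmas \ref{lem:root0} and \ref{lem:root1}, each parity of $s_2$ has lower density $1/2-o(1)$ in $\cE(Y)$ as $Y\to\infty$. Now apply Lemma \ref{lem:atmostone}.
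\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:average}]
It remains to bound the contribution of the curves with $s_2\ge2$. We have $s_2(E)^2\ll|\Sel_2(E)|$, and $|\Sel_2(E)|$ has bounded average on $\cF$ (\cite{BS} for $\cF_1$, and \cite{Rut,Alp} for $\cF_0$). By the Cauchy--Schwarz inequality, we may therefore ignore subsets of $\cF$ of sufficiently small density.

Up to such a subset, $\cE(Y)$ lies in a finite disjoint union of cells whose density is at most twice that of $\cE(Y)$. On each cell, $|\Sel_2(E)|$ has average at most $1+2C$, by Proposition \ref{prop:count}. If the curves with $s_2\ge2$ have upper density $\varepsilon$ in $\cE(Y)$, a second application of the Cauchy--Schwarz inequality shows that they contribute $O(\sqrt\varepsilon)$ to the average of $s_2$. Lemma \ref{lem:atmostone} completes the proof.
\end{proof}

\end{document}
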